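# Root Systems and Polarization Types of Lagrangian Fibrations in Dimension at Least Twelve

Claude

*Autonomous unpublished manuscript*

**Abstract.** The sections of a Lagrangian fibration over a general line give rise to a root system. In dimension at least twelve we rule out the exceptional cases $E_6,E_7,E_8$ by bounding the degree of a polarization from both sides. It follows that a hyperkähler manifold of dimension at least twelve with $b_2\ge7$ is of $\mathrm{K3}^{[n]}$-type, is of generalized Kummer type, or deforms to a fibration in Prym varieties of a linear system on a surface, up to isogeny. The bound on the dimension is optimal.

## 1. Introduction

Wieneck showed that Lagrangian fibrations of $\mathrm{K3}^{[n]}$-type are principally polarized [W1], and that those of generalized Kummer type have polarization type $(1,\dots,1,d,\frac{n+1}{d})$ with $d^2\mid n+1$ [W2]. Both proofs deform the fibration to a Beauville–Mukai system, which is built from curves on a surface. We ask whether an arbitrary hyperkähler manifold can be reached in this way. By the SYZ theorem [EM], [OA1] and the base theorem [OA2], every such manifold with $b_2\ge5$ deforms to one with a Lagrangian fibration over $\mathbb P^n$.

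**Theorem 1.1** (Section 7). *Let $X$ be an irreducible holomorphic symplectic manifold of dimension $2n\ge12$ with $b_2(X)\ge7$. Then one of the following holds.*

1. *$X$ is of $\mathrm{K3}^{[n]}$-type.*
2. *$X$ is of generalized Kummer type.*
3. *A deformation of $X$ has a Lagrangian fibration over $\mathbb P^n$ of the following kind. There is a double cover $S\to Y$ of a surface $Y\subset(\mathbb P^n)^\vee$, and the fibre over a general point $t$ is isogenous to the moving part of the Prym variety of the hyperplane section defined by $t$. If $b_3(X)=0$, then $S$ is a K3 surface with rational double points and the covering involution is antisymplectic.*

This is false for $n=5$. O'Grady's tenfolds have $b_3=0$ and $b_2=24$, whereas the K3 surface that we construct in (3) forces $b_2\le23$.

The theorem falls short of a complete classification, because we do not exclude (3). Relative Prym varieties do exist as singular symplectic varieties [ASF], [BCG+].

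The closest earlier work is that of Fu, Wang and Zheng [FWZ2]. They prove that for $n\ge10$ a manifold with $b_2\ge23$ is of $\mathrm{K3}^{[n]}$-type. They take the sections of the fibration over the lines through a point $t$ and evaluate them at $t$. One of the resulting maps has a curve as its image, unless a certain root system has components $E_r$ with $n-1\le r\le8$. This is why their result begins at $n=10$. The exception is a real one, since $E_6$ occurs for $n=5$ in the fibration of [LSV]. Our main contribution removes it for $n\ge6$.

**Theorem 1.2** (Theorem 4.6). *Let $n\ge6$ and $b_2\ge7$, and let the fibration be general and minimal in the sense of 2.1. Then some evaluation map has a curve as its image.*

In the exceptional case, the images of the roots have characteristic numbers that satisfy a quadratic relation. The relation comes from the period polynomial of the cusp form of weight twelve. Its solutions have large denominators, so the degree of the polarization is large. On the other hand, Sawon's formula for the discriminant [Saw] and an inequality of Jiang [Jia] show that this degree is small.

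The evaluation maps, the root system, the alternative in Proposition 3.4 and the passage from a curve to a surface are ideas of [FWZ2]. We quote the foundational results of that paper and prove the later steps in the form needed for $b_2\ge7$. The use of conormal cycles together with Weyl groups is inspired by Krämer [Krä].

**Structure of the paper.** Section 2 collects facts on fibrations. Section 3 constructs the root system, and Section 4 treats the exceptional types. Section 5 constructs the surface. Section 6 compares the fibration with a Beauville–Mukai system, and Section 7 concludes.

## 2. Hyperkähler manifolds and lines in the base

Throughout, $X$ is an irreducible holomorphic symplectic manifold of dimension $2n\ge12$ with $b_2\ge7$. We write $\sigma$ for its symplectic form and $q$ for its Beauville–Bogomolov form, and put $m=n-1$. Tate twists are omitted.

**2.1. Choice of a fibration.** Let $f:X\to B=\mathbb P^n$ be a Lagrangian fibration and $\lambda=c_1(f^*\mathcal O(1))$. The class $\lambda$ is primitive [KV], [KOS].

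We call $f$ *general* if $X$ is projective and very general among the deformations on which $\lambda$ and an ample class stay of type $(1,1)$. Then $\rho(X)=2$. We call $f$ *minimal* if
$$q(v,H^2(X,\mathbb Z_p))\subset \operatorname{Div}(\lambda)\,\mathbb Z_p$$
for every prime $p$ and every isotropic $v\in H^2(X,\mathbb Z_p)$.

**Lemma 2.1.** *Some deformation of $X$ has a general minimal fibration.*

*Proof.* The quadric $q=0$ has a rational point by Meyer's theorem, so it satisfies weak approximation. The divisibility of a primitive vector is a locally constant function on its $p$-adic points, and is a unit if $p\nmid\operatorname{disc}q$. Hence one primitive isotropic class minimizes the divisibility at all primes. The proof of [FWZ1, Prop. 2.1] realizes any primitive isotropic class, up to sign, by a general fibration. ∎

From now on $f$ is general and minimal.

**2.2. Singular fibres.** Let $U\subset B$ be the locus of smooth fibres and $\Delta$ the discriminant divisor. Let $\Lambda$ be the local system $H_1(X_t,\mathbb Z)$ and $V=\Lambda_{\mathbb Q}$. Let $\theta_0$ be the primitive polarization on $\Lambda$. We fix a positive rational multiple $\theta$ of $\theta_0$, to be specified in 3.2, and use it to identify $V$ with $R^1f_*\mathbb Q$. The $\theta$-dual of a lattice $L\subset V$ is denoted by $L^*$.

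Let $\ell$ be a general line. For $s\in\ell\cap\Delta$ let $\gamma_s$ be the local monodromy, and put $V_s=\operatorname{im}(\gamma_s-1)$ and $\Lambda_s=\Lambda\cap V_s$. The fibre $X_s$ is reduced, of type I, II, III or IV, by [KOS, Cor. 1.2]; see also [FWZ1, §2.2].

* In type I, $\gamma_s$ is a transvection.
* In types II, III, IV, $V_s$ has dimension two and $\gamma_s$ has order $6,4,3$ respectively.

Near $s$, the smooth locus of $f^{-1}(\ell)\to\ell$ is a torsor under the Néron model [Kim]. Its component group is $\Lambda_s/(\gamma_s-1)\Lambda$.

Let $B^\circ\subset B$ be an open set, with complement of codimension two, over which only such fibres occur. Write $j$ for the inclusion of the smooth locus. Then $R^1f_*\mathbb Z=j_*\Lambda^*$ on $B^\circ$.

**Lemma 2.2.** *The lattices $\Lambda_s$ span $\Lambda$.*

*Proof.* Otherwise a nonzero homomorphism $\Lambda\to\mathbb Z/p$ kills all of them. It is monodromy invariant, and locally it is the reduction of an invariant integral class. So it is a section of $R^1f_*\mathbb Z/p$ on $B^\circ$. Since $f^{-1}(B^\circ)$ is simply connected, its Leray differential is a nonzero class in $H^2(B^\circ,\mathbb Z/p)$ with zero pullback. This contradicts the primitivity of $\lambda$. ∎

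**2.3. Evaluation maps.** Let $T\subset H^2(X,\mathbb Q)$ be the transcendental part. Fix a very general $t\in U$. Let $A$ be the abelian variety of translations of $X_t$, and $\Sigma\cong\mathbb P^m$ the space of lines through $t$. The following is proved for $n\ge6$ and $b_2\ge7$ in [FWZ2, 2.2–2.7 and 3.1–3.4].

**Theorem 2.3** (Fu–Wang–Zheng).

1. *The period map of $f$ is generically finite. The connected monodromy group of $V$ is $\operatorname{Sp}(V)$, and the Mumford–Tate group of $V_t$ is $\operatorname{GSp}(V)$.*
2. *We have $T=IH^1(B,V)$ and $H^1(\ell,j_*V)=T\oplus W$, where $W$ has type $(1,1)$. The monodromy group $G$ of $W$ is finite, $W^G=0$, and $W$ is absolutely irreducible if it is nonzero. For a general plane $\Pi$, the nonconstant part of the Radon transform of $IC(V|_\Pi)$ is simple with generic stalk $W$.*
3. *Let $D\to\Sigma$ be the normal $G$-cover defined by $W$. It is irreducible. Each $w$ in a lattice of $W$ defines sections over the lines, and their values at $t$ form a morphism $u_w:D\to A$. It is additive and equivariant in $w$, and nonconstant for $w\ne0$.*
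4. *For $w\neq0$, the quotient $D/\operatorname{Stab}(w)$ is the normalized projective conormal variety of $u_w(D)$, and its map to $\Sigma$ is the Gauss map.*

We give $W$ the positive definite form $(\ ,\ )$ induced, up to sign, by the cup product and $\theta$. We compute in the image $\mathcal R$ of $H^*(D,\mathbb Q)$ in the cohomology of a resolution of $D$.

Let $h\in\mathcal R^2$ be the hyperplane class of $\Sigma$. For $a\in V_t$ put $a_w=u_w^*a$, extended linearly to all $w\in W$. The map $a\otimes w\mapsto a_w$ is injective, by irreducibility. For a symplectic basis $a^i,b^i$ of $V_t$ put $\theta_w=\sum_i a^i_wb^i_w$. This is the pullback of a polarization of $A$, so it is nef.

**Lemma 2.4.**

1. *Let $i<m$. Every $G$-equivariant morphism of Hodge structures $V_t^{\otimes(2i+1)}\otimes W\to\mathcal R^{2i+1}$ has image in the span of the classes $h^ia_w$.*
2. *If $w$ runs through an orthonormal basis of $W_{\mathbb R}$, then $\sum_wa_wb_w=\theta(a,b)\,h$.*

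*Proof.* (1) This is the argument of [FWZ2, Prop. 3.5], which works in all odd degrees. The complex $IC(W)$ on $\Sigma$ is a summand of the direct image of $IC(V)$ from $\operatorname{Bl}_tB$. Hence
$$IH^{2i+1}(\Sigma,W)\subset IH^{2i+2}(B,V)\oplus V_t .$$
The first summand does not depend on $t$, so it contains no constituent of an odd tensor power of $V_t$. The classes $h^ia_w$ account for the second summand, by hard Lefschetz.

(2) The left side is $G$-invariant, hence a multiple of $h$. We test it on the pencil of lines through $t$ in a general plane $\Pi$. The system $V$ has no invariants on any of these lines, because $V_t$ is simple and the period map is generically finite. So the Leray spectral sequence identifies $IH^2(\operatorname{Bl}_t\Pi,V)$ with the first cohomology of the pencil with coefficients in $j_*W$, compatibly with cup products.

Let $E$ be the exceptional curve. Evaluating a section at $t$ means restricting it to $E$, so $a\cdot[E]$ corresponds to $\pm(a_w)_w$. The formula follows from $E^2=-1$, and its sign from positivity. ∎

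## 3. A root system as a monodromy invariant

**3.1. The discriminant is not linear.**

**Lemma 3.1.** *Some component $\Delta_1$ of $\Delta$ is not a hyperplane.*

*Proof.* Suppose that all components are hyperplanes. By [Var, §4] one of them, $H=\{y=0\}$, is of type I. Let $H^\circ$ be the complement in $H$ of the other components. Near $H^\circ$ the vanishing cycle $v$ is defined up to sign, and integrating $\sigma$ over $v$ gives a closed one-form $dz$.

The form $\sigma$ identifies $T_B$ with the Hodge bundle of Deligne's extension [Var, §2]. So $dz$ is holomorphic and nowhere zero along $H^\circ$. A cycle not orthogonal to $v$ gives a closed form $c\log y\,dz+(\text{holomorphic})$ with $c\ne0$, so $dy\wedge dz$ vanishes on $H^\circ$.

Therefore $\varphi=(\partial z/\partial y)^{-2}$ is a nowhere vanishing section of $\mathcal O(2)$ on $H^\circ$. It is meromorphic on $H$ by regularity of the Gauss–Manin connection. So it is a product of powers of linear forms.

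We claim that $\varphi$ has order at most one at every $b\in H$. Near $b$ the divisor $\Delta$ is a cone. Choose a small ball $\Omega$ near $b$, centred on $H^\circ$ and missing the other components. Let $\rho_\varepsilon$ be the dilation with centre $b$ and ratio $\varepsilon$.

The Hodge metric $\eta$ on $T_U$ is bounded by a multiple of $f_*(\omega^{n+1})$, where $\omega$ is a Kähler form on $X$. Since $f$ is flat, this current has continuous local potentials [Vch]. Its Lelong numbers vanish, so the mass of $\rho_\varepsilon^*\eta$ on $\Omega$ tends to zero.

The Schwarz lemma on punctured discs transverse to $H$ bounds the Hodge norm of the monodromy logarithm, hence that of $v$, on $\rho_\varepsilon(\Omega)$, uniformly in $\varepsilon$. Thus $i\,dz\wedge d\bar z\le C\eta$ there, and $\rho_\varepsilon^*dz\to0$ at the centre of $\Omega$. This says that $\varepsilon\,\varphi^{-1/2}\to0$ along the ray, which proves the claim.

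As $\varphi$ has degree two, some linear form $l$ occurs in it with exponent one. The restriction of $\varphi/l$ to $\{l=0\}$ has degree one, so it vanishes along a hyperplane. At a general point of that hyperplane $\varphi$ has order at least two, a contradiction. ∎

**3.2. Roots.** We have $W\ne0$. Otherwise the simple perverse sheaf in Theorem 2.3(2) would be supported on the curve dual to $\Delta_1\cap\Pi$. Then $V$ would be imprimitive or have finite monodromy, contrary to Theorem 2.3(1).

Let $\ell$ be close to a general tangent line of $\Delta_1$, and let $s,s'$ be the two nearby points of $\ell\cap\Delta_1$. For $v\in V_s$, the short arc from $s$ to $s'$ with coefficient $v$ defines a class $\alpha(v)\in H^1(\ell,j_*V)$. Let $g\in G$ be the monodromy around the tangent lines.

The half twist exchanging $s$ and $s'$ shows that $\operatorname{im}(g-1)\subset\alpha(V_s)$ and that $g$ acts on $\alpha(V_s)$ by $-\gamma_s^{\pm1}$. The Radon transform preserves characteristic cycles away from the zero section [Bry]. Hence $\operatorname{rk}(g-1)=\dim V_s$, and $\alpha$ identifies $V_s$ with $\operatorname{im}(g-1)\subset W$. We now write $g$ as a product of reflections that preserve a $G$-invariant lattice.

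*Type I.* Scale $\theta$ so that $\gamma_s(a)=a\pm\theta(a,v)v$ for a generator $v$ of $\Lambda_s$. Then $\alpha(v)$ has square $2$, and $g$ is the reflection in it.

*Type II.* The map $\gamma_s-1$ is invertible on $\Lambda_s$, so $\Lambda=\Lambda_s\oplus\Lambda_s^\perp$. Scale $\theta$ so that $\Lambda_s$ is unimodular. Then $\alpha(\Lambda_s)$ is the lattice $A_2$, and $g$ is its rotation of order three. Its roots lie in $H^1(\ell,j_*\Lambda^*)$ and pair integrally with this group. So their reflections preserve $W\cap H^1(\ell,j_*\Lambda^*)$.

*Types III and IV.* Here $g$ is a rotation of order $4$ or $6$. Let $N\subset W$ be any invariant lattice and $N_g=N\cap\operatorname{im}(g-1)$. The projection of $N$ to this plane lies in $(g-1)^{-1}N_g$, which contains $N_g$ with index $2$ or $1$. So the isometry group of $N_g$, which is the Weyl group of $B_2$ or $G_2$, preserves $N$.

These reflections and their $G$-conjugates generate a Weyl group normalized by $G$. Let $R$ be its root system. Since $W$ is irreducible, $R$ spans $W$ and $G$ permutes the irreducible components of $R$ transitively.

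**Lemma 3.2.** *If $R$ is simply laced, then $\Delta_1$ has type I or II, and $\pm G$ acts transitively on $R$. If the components are $E_6$ or $E_7$, it also acts transitively on the set of minuscule weights of the components.*

*Proof.* Types III and IV give subsystems $B_2$ and $G_2$. In type I the group $G$ contains the Weyl group.

In type II, let $\alpha$ be a root in the plane of $g$. Let $w$ be a root outside this plane, or a minuscule weight, with $(w,\alpha)=-1$. Then $w$ projects to a minuscule weight of $A_2$, so $w+\alpha=g^{\pm1}w$. Hence the orbits of $\pm G$ on these vectors are stable under the generating reflections. ∎

**3.3. Curves or exceptional types.**

**Lemma 3.3.** *Let $W=W_1\oplus\dots\oplus W_k$ be an orthogonal decomposition permuted by $G$. Let $\beta=\sum\theta_w$, summed over an orthonormal basis of $W_1$. Then either $u_w(D)$ is a curve for all $0\ne w\in W_1$, or all of the following hold:*

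* *the maps $u_w$, $w\in W_1$, are jointly generically finite, and $\dim W_1\ge m$;*
* *for some $0<\kappa\le1/k$, with $\kappa=1$ if $k=1$, we have*
$$\sum_w a_wb_w=\tfrac1n\theta(a,b)\,\beta,\qquad \beta\,c_{w'}=n\kappa\,h\,c_{w'}\quad(w'\in W_1),\tag{3.1}$$
*where the sum is again over an orthonormal basis of $W_1$.*

*Proof.* Apply Lemma 2.4(1) to the map which multiplies $c_w$, for $w\in W_i$, by the class $\beta$ of the summand $W_i$. This gives the second equation for some $\kappa$. Hence $\beta^2=n\kappa h\beta$. If $\kappa=0$, the joint image of the $u_w$ is a curve.

Otherwise $\beta^m\ne0$, and the joint map is generically finite. For holomorphic $a,b,c$, the three-form $(\sum a_wb_w)c_{w'}$ vanishes by Lemma 2.4(1), because the classes $ha_w$ have no $(3,0)$-part. The forms $c_{w'}$ span the generic cotangent space, so $\sum a_wb_w=0$. The primitive part of $\bigwedge^2V_t$ is irreducible, and the first equation follows.

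Taking $b=\bar a$ gives $(\sum a_w\bar a_w)^m\ne0$, so $\dim W_1\ge m$. Lemma 2.4(2) gives $\beta h^{m-1}=\frac nk h^m$, and $\beta=nh$ if $k=1$. The Hodge index theorem then gives $\kappa\le1/k$. ∎

**Proposition 3.4.** *Suppose that no $u_w(D)$ is a curve. Then the components of $R$ have type $E_r$ with $m\le r\le8$, and (3.1) holds for their spans.*

*Proof.* By Lemma 3.3 the components have rank at least $m\ge5$. A component $B_r$, $C_r$ or $D_r$ has a canonical decomposition into orthogonal lines, which contradicts the same lemma.

Consider a component of type $A$. Let $e_i$ be the weights of its standard representation, and abbreviate $u_i,a_i,\theta_i$ for $w=e_i$. The stabilizer of the component permutes the $\pm e_i$ and is transitive on the indices. Cubing the coordinates and projecting back to $W$ is an equivariant map. So Lemma 2.4(1) shows that $u_i^*=u_j^*$ on primitive classes in $H^3(A)$, and that
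$$\theta_ia_i-\theta_ja_j=c\,h\,(a_i-a_j)\tag{3.2}$$
for some constant $c$.

Suppose that the $du_i$ have rank at least three. Since $\bigwedge^3du_i=\bigwedge^3du_j$, they have the same kernel. This kernel is zero, by generic finiteness. As $m>3$, it follows that $du_i=\zeta\,du_j$ with $\zeta^3=1$. This contradicts the injectivity of $a\otimes w\mapsto a_w$.

Suppose that they have rank two, and let $P_i$ be the plane spanned by the holomorphic $a_i$ in the generic cotangent space. Let $a$ be holomorphic, and note that $\theta_i^2a_i=0$.

* If $c\ne0$, multiply (3.2) by $\theta_i\theta_j(\bar a_i-\bar a_j)$.
* If $c=0$, multiply it by $\theta_i\bar a_j$.

In both cases $\int\theta_i\theta_j\,y\bar y\,h^{m-3}=0$ for a nonzero holomorphic one-form $y$. The integrand is semidefinite, so it vanishes pointwise, and this forces $P_i=P_j$. This again contradicts generic finiteness. ∎

## 4. Polarization types in the exceptional case

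In this section we assume that no $u_w(D)$ is a curve. Thus $R=E_r^{\,k}$ and $6\le n\le9$. The form $\theta$ is scaled as in 3.2, so the roots have square $2$. Let $Q$ be the root lattice.

**4.1. Characteristic numbers.** For $j\le5$ define $\mu_j\ge0$ by
$$\sum_{\alpha\in R}\theta_\alpha^{\,j}=n(n-1)\cdots(n-j+1)\,\mu_j\,h^j .$$
The only Hodge classes in $\bigwedge^{2j}V_t^\vee$ are the multiples of $\theta^j$. Hence
$$\sum_{\alpha\in R}a^1_\alpha\cdots a^{2j}_\alpha=\mu_j\operatorname{Pf}\big(\theta(a^i,a^{i'})\big)\,h^j\tag{4.1}$$
for all $a^1,\dots,a^{2j}\in V_t$. By Lemma 3.2 and the Khovanskii–Teissier inequalities, and since $n\ge6$,
$$\mu_1\mu_3\le\tfrac54\mu_2^2,\qquad \mu_2\mu_4\le\tfrac43\mu_3^2,\qquad \mu_3\mu_5\le\tfrac32\mu_4^2.\tag{4.2}$$

Regard $a\mapsto a_w$ as an element $\xi_w$ of the graded tensor product $\mathcal R\otimes\bigwedge V_t^\vee$. These elements are even, so they commute. They are the coordinates of a vector $\xi$ of $W$ with coefficients in this algebra. Put $x=\frac12(\xi,\xi)$. Lemma 2.4(2) gives $x=-h\otimes\theta$, so $x^5\ne0$. Equation (4.1) becomes
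$$\sum_{\alpha}\xi_\alpha^{2j}/(2j)!=\mu_j\,x^j/j!.$$

**Proposition 4.1.** *We have*
$$12\,\mu_1\mu_5-25\,\mu_2\mu_4+15\,\mu_3^2=0.\tag{4.3}$$

*Proof.* Consider the odd period polynomial of the cusp form of weight twelve [KZ]:
$$\begin{aligned}F(y,z)&=4y^9z-25y^7z^3+42y^5z^5-25y^3z^7+4yz^9\\&=yz(y^2-z^2)^2(y^2-4z^2)(4y^2-z^2).\end{aligned}$$
It is symmetric, odd in each variable, and zero for $y=\pm z$. It satisfies
$$F(y_1,y_2)+F(y_2,y_3)+F(y_3,y_1)=0\quad\text{if }y_1+y_2+y_3=0.$$
Two roots with product $-1$ belong to a unique triple of roots with sum zero. Therefore
$$\sum_{\alpha,\alpha'\in R}(\alpha,\alpha')\,F(\xi_\alpha,\xi_{\alpha'})=0.\tag{4.4}$$

By Lemma 2.4(1), $\sum_\alpha\xi_\alpha^{2j-1}\alpha=c_jx^{j-1}\xi$ for $j\le5$. Pairing with $\xi$ gives
$$(c_1,\dots,c_5)=(\mu_1,\ 6\mu_2,\ 60\mu_3,\ 840\mu_4,\ 15120\mu_5).$$
Now (4.4) reads $8c_1c_5-50c_2c_4+42c_3^2=0$, which is (4.3). ∎

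The proof needs $m\ge5$. For the intermediate Jacobian of a cubic threefold one has $m=4$ and $(\mu_1,\dots,\mu_4)=(24,6,2,1)$.

**Lemma 4.2.** *For $r=6,7,8$ we have $(\mu_1,\mu_2)=(24,6\kappa),(36,8\kappa),(60,12\kappa)$ respectively. Moreover*
$$0<\mu_3\le2\kappa^2,\qquad\mu_4>0,\qquad\mu_5\le\frac{55\,\mu_3^2}{36\,\mu_1}.$$
*If $k=1$, then the following hold as well:*

* $E_6$: $\ \mu_3^2\le\frac{72}{25}$, $\ \mu_4\le\frac{16}{25}$, $\ \mu_5\le\frac{11}{60}$;
* $E_7$: $\ \mu_3^2\le\frac{108}{35}$, $\ \mu_4\le\frac{18}{35}$, $\ \mu_5\le\frac{11}{84}$;
* $E_8$: $\ \mu_3=2$, $\ 12\mu_5=5\mu_4-1$, $\ \frac15\le\mu_4\le\frac49$.

*Proof.* For $E_6,E_7,E_8$, the sum $\sum(\alpha,y)^2$ is $24,36,60$ times $|y|^2$, and $\sum(\alpha,y)^4$ is $18,24,36$ times $|y|^4$. For $E_8$ we also have $\sum(\alpha,y)^6=30|y|^6$. Let $x_i$ be the part of $x$ belonging to the $i$-th component. By (3.1), $\sum_ix_i^j=\kappa^{j-1}x^j$. This gives $\mu_1$ and $\mu_2$.

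Embed each component in $E_8$ and project the remaining roots of $E_8$ to its span. The nonzero projections are the minuscule weights, all with the same multiplicity. Define $\nu_j$ for this family as $\mu_j$ was defined for $R$. Then
$$\mu_j+\nu_j=60,\ 12\kappa,\ 2\kappa^2\qquad(j=1,2,3),$$
and so $\nu_2=\kappa\nu_1/6$.

By Lemma 3.2 the $\nu_j$ satisfy (4.2). Hence $\nu_3\le\frac54\kappa^2$ and $12\nu_5\le5\nu_4$. In particular $\mu_3>0$. Then (4.3) gives $\mu_4>0$, and together with (4.2) it gives the bound on $\mu_5$.

Let $k=1$. For the full system $E_8$, the equation $\sum\xi_\alpha^{2j-1}\alpha=c_jx^{j-1}\xi$ is a polynomial identity when $j\le3$. Each term of (4.4) contains such a factor. So (4.3) also holds for the numbers $\mu_j+\nu_j$, that is,
$$12(\mu_5+\nu_5)=5(\mu_4+\nu_4)-1.$$
Hence $12\mu_5\ge5\mu_4-1$, with equality for $E_8$. Then (4.3) gives $15\mu_3^2\le(25\mu_2-5\mu_1)\mu_4+\mu_1$. The listed bounds follow from this and $\mu_4\le4\mu_3^2/(3\mu_2)$. ∎

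**4.2. Integrality.** Put $\Lambda'=\sum_s(\gamma_s-1)\Lambda^*\subset\Lambda^*$ and $L=\Lambda+\Lambda'$. Let $(d_1,\dots,d_n)$ be the type of $\theta$ on $L$. The $d_j$ are positive rational numbers with $d_{j+1}/d_j\in\mathbb Z$. Put $P_j=d_1\cdots d_j$.

**Lemma 4.3.** *The numbers $N_j=P_j\mu_j$ are integers for $j\le5$.*

*Proof.* We first show that $(\gamma_s-1)\Lambda=\Lambda_s$ for $s\in\Delta_1$. This is clear in type II.

In type I write $\theta(\Lambda,v)=e\mathbb Z$, and suppose that $e\ge2$. Represent each root by an arc between two points of $\ell\cap\Delta_1$ carrying a vanishing cycle. Its signed endpoints form a vector $\pm e_s\pm e_{s'}$. Interior crossings of two arcs contribute multiples of $e$. So the product of two roots is congruent modulo $e$ to the standard product of these vectors. Thus orthogonal roots have equal or disjoint supports, and roots with product $-1$ have supports that meet.

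Take a diagram $E_6$ in $R$ with centre $\alpha_0$. Two of its three neighbours, $\alpha_1$ and $\alpha_2$, must have the same support. We may assume that $\alpha_1$ has a further neighbour $\alpha_3$. Then $\alpha_3$, and hence $\alpha_0$, has that support too. If $e=2$, this makes $(\alpha_1,\alpha_3)$ even. If $e>2$, it makes $\alpha_0$ orthogonal modulo $e$ to $\alpha_1$ or to $\alpha_2$. Both are absurd, so $e=1$.

Now let $M$ be $\Lambda$ or $\Lambda'$. It is spanned by the lattices $M\cap V_s$, by Lemma 2.2 or by definition. A torsion class in $H^1(\ell,j_*M^*)$ is the coboundary of a vector of $V$ that pairs integrally with every $M\cap V_s$. So this group is torsion-free. It contains $R$, because $(\gamma_s-1)M^*\supset\Lambda_s$ for $s\in\Delta_1$.

Over an open subset of $D/\operatorname{Stab}(\alpha)$, the root $\alpha$ is therefore an invariant integral class on the family of punctured lines. Since $M^*$ has no invariants on these lines, $\alpha$ extends uniquely to the total space. Restricting to the section given by $t$ shows that, for $a\in M$, the class $a_\alpha$ is integral on a resolution of $D/\operatorname{Stab}(\alpha)$.

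This then holds for all $a\in L$. Multiply (4.1) by $h^{m-j}$ and integrate over these quotients, one for each orbit of roots. ∎

**4.3. The lower bound.**

**Proposition 4.4.** *If $k\ge2$, then $P_n\ge20^{n/4}$. If $k=1$, then $P_n\ge103\cdot(5/2)^{n-6}$.*

*Proof.* We have $P_n\ge P_j^{n/j}$, and $P_j\ge1/\mu_j$ whenever $\mu_j>0$.

Let $k\ge2$, so that $\kappa\le\frac12$. If $\mu_5>0$, then $P_5>62$ by Lemma 4.2. If $\mu_5=0$, then $\mu_4=3\mu_3^2/(5\mu_2)\le\frac1{20}$. Either way the bound follows.

Let $k=1$. The integrality of $N_2$ and $N_3$ gives
$$d_2\in\mathbb Z\ \ (E_6),\qquad d_2\in\tfrac12\mathbb Z\ \ (E_7),\qquad d_3\in\mathbb Z\ \ (E_8).$$
It suffices to prove $P_6\ge103$, since then $d_6>2$ and so $d_6\ge\frac52$.

Suppose that $P_6<103$. Then $P_4d_5^2<103$, and $d_4>1$ because $\mu_4<1$. We say that a prime divides a rational number if it divides its numerator. Every prime dividing one of $P_1,\dots,P_5$ divides $d_5$.

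*The case $E_8$.* Here $P_4\in\frac12\mathbb Z$ and $P_4\ge\frac94$. So $(d_5,P_4)$ is one of
$$(2,4),\ (2,8),\ (2,16),\ (3,3),\ (3,\tfrac92),\ (3,9),\ (4,4),\ (5,\tfrac52).$$
We have $12N_5=d_5(5N_4-P_4)$ and $\frac15P_4\le N_4\le\frac49P_4$. None of the eight pairs admits an integral solution.

*The cases $E_6$, $E_7$ with $5\nmid d_5$.* Then $P_1,\dots,P_5$ are $5$-adic units, and (4.3) gives $5\mid N_5$.

If $N_5=0$, then $3\mu_3^2=5\mu_2\mu_4$, so $5\mid N_4$ and $\mu_4<\frac3{10}$. Thus $P_4>16$ and $d_4\ge3$, a contradiction.

So $N_5\ge5$. For $E_7$ we get $P_5>38$ and $d_5\ge3$, a contradiction. For $E_6$ we get $P_5>27$ with $P_5\in\frac16\mathbb Z$. The only possibility is $d_5=2$, $P_5=32$, $N_5=5$. Then (4.3) reads $\mu_3^2=10\mu_4-3$, which has no solution modulo $5$.

*The cases $E_6$, $E_7$ with $5\mid d_5$.* If $5\nmid d_4$, then $P_6\ge25d_4^2P_4>103$. So $5\mid d_4$.

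For $E_6$ this forces $d_4=d_5=5$. We have $P_3\in\frac16\mathbb Z$ and $P_3\ge1/\mu_3>\frac12$, and $2$ does not divide $P_3$. So $P_3\ge\frac56$ and $P_6\ge125\cdot\frac56>103$.

For $E_7$ we have $d_5<\frac{15}2$, so $P_1,\dots,P_5$ are $3$-adic units. Relation (4.3) reads
$$15\mu_3^2=200\mu_4-432\mu_5.$$
It gives $3\mid N_4$, so $P_4\ge\frac{35}6$ and $d_4=d_5=\frac52$. Then $P_4$ is a power of $5$ divided by $16$ or $32$. This leaves only
$$(d_1,\dots,d_4)=(\tfrac12,\tfrac52,\tfrac52,\tfrac52),\qquad\mu_4=\tfrac{48}{125}.$$
Now $\mu_3\in\frac8{25}\mathbb Z$ and $6\mu_4\le\mu_3^2\le\frac{108}{35}$ give $\mu_3=\frac85$. Hence $\mu_5=\frac4{45}$, which is not $3$-integral. ∎

**4.4. The upper bound.** Put $\delta=\sum_s\dim V_s$. The Euler characteristic of $j_*V$ on $\ell$ gives
$$\delta=4n+(b_2-2)+kr>5n .$$

**Proposition 4.5.** *We have $P_n\cdot\big(\delta-\log(2\operatorname{disc}Q)\big)^n<24^n\,n!$.*

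*Proof.* Put $I=[L:\Lambda]$, so that the Pfaffian of $\theta$ on $\Lambda$ is $P_nI$.

*Step 1: transvections.* At a point of type II, III or IV, the lattice $\Lambda_s$ has a basis $v,v'$ in which $\gamma_s$ is the product of two elementary matrices, with off-diagonal entries $\pm1$ and $\pm e$. Here $e=1,2,3$ respectively. Extend the two factors by the identity on $V_s^\perp$. They preserve $\Lambda$, since $(\gamma_s-1)\Lambda\subset\mathbb Zv+\mathbb Zv'$.

In this way we obtain $\delta$ transvections
$$\tau_i(a)=a+\omega_i\,\theta(a,v_i)\,v_i,\qquad\tau_\delta\cdots\tau_1=1 .$$
The $v_i$ are primitive in $\Lambda$ and span it, and the $\omega_iv_i$ span $\Lambda'$.

*Step 2: Sawon's formula.* Let $X_\ell=f^{-1}(\ell)$, and let $Z$ be the critical scheme of $X_\ell\to\ell$. The exact sequence
$$0\to f^*\Omega_B\to T_{X_\ell}\to f^*T_\ell\to\mathcal O_Z\to0$$
gives $c_2(X)|_{X_\ell}=[Z]$.

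Over a point of type I, $Z$ consists of $[\Lambda_s:(\gamma_s-1)\Lambda]$ abelian varieties with lattice $\Lambda_s^\perp/\Lambda_s$. Over the other points it has multiplicity $e+1$ along an abelian variety whose lattice is contained in $\Lambda/\Lambda_s$. Hence
$$\int_Z\frac{\theta^{n-1}}{(n-1)!}\ \ge\ P_nI\sum_i|\omega_i|.$$
The Hitchin–Sawon identity, applied as in [Saw], now gives
$$P_nI\Big(\sum_i|\omega_i|\Big)^n\le24^nn!\int_X\operatorname{td}^{1/2}(X)<24^nn!.\tag{4.5}$$
The last inequality is Jiang's theorem that $\int_X\operatorname{td}^{1/2}(X)<1$ for $n>1$ [Jia].

*Step 3: a discriminant.* The torsion-free group $H=H^1(\ell,j_*\Lambda^*)$ is the middle cohomology of
$$\Lambda^*\xrightarrow{\ \partial\ }\mathbb Z^\delta\xrightarrow{\ \pi\ }\Lambda',\qquad(\partial a)_i=\theta(\tau_{i-1}\cdots\tau_1a,v_i),\qquad\pi(y)=\sum\omega_iy_iv_i .$$
Up to sign, its cup product is induced by
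$$\Phi(y,z)=\sum_i\omega_iy_iz_i-\sum_{i<i'}\omega_i\omega_{i'}\,\theta(v_i,v_{i'})\,y_iz_{i'};$$
see [DW]. One checks that $\Phi(\partial a,z)=\Phi(z,\partial a)=\theta(a,\pi z)$.

Compute $\det\Phi$ in a basis adapted to $\operatorname{im}\partial\subset\ker\pi$. Since $\Lambda'\subset L$, we obtain
$$\prod_i|\omega_i|=|\operatorname{disc}H|\cdot\Big(\frac{\operatorname{covol}\Lambda'}{\operatorname{covol}\Lambda}\Big)^2\ge\frac{|\operatorname{disc}H|}{I^2}.\tag{4.6}$$

The lattice $H$ pairs integrally with parabolic classes whose cocycles take values in $\Lambda$. This has two consequences. First, the form on $H$ has values in $\frac1I\mathbb Z$, because $I\Lambda'\subset\Lambda$. Second, the projection of $H$ to $W$ lies in the dual of $Q$. For $T_0=H\cap T$ this gives
$$|\operatorname{disc}H|\ge|\operatorname{disc}T_0|/\operatorname{disc}Q.\tag{4.7}$$

*Step 4: minimality.* Every element of $T_0$ lifts to $\lambda^\perp\subset H^2(X,\mathbb Z)$. Indeed, $\pi_1(\ell\cap U)\to\pi_1(U)$ is onto, so restriction on $H^1(-,\Lambda^*)$ has torsion-free cokernel. The element therefore extends to $H^1(B^\circ,R^1f_*\mathbb Z)$. Its Leray differential vanishes rationally and lies in the torsion-free group $H^3(B^\circ,\mathbb Z)$.

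The proof of Lemma 4.3 shows that $\theta$ takes the value $1$ on $\Lambda$. So $\theta_0=e_0\theta$ with $e_0\in\mathbb Z$. Define $\varepsilon$ by $y|_{X_t}=\varepsilon\,q(\lambda,y)\,\theta_0$ for $y\in H^2(X,\mathbb Z)$. Then $\varepsilon\operatorname{Div}(\lambda)\in\mathbb Z$, and by the Fujiki relation the form on $T_0$ is $\pm e_0\varepsilon q$. As $f$ is minimal, every isotropic vector of $T_0\otimes\mathbb Z_p$ pairs integrally with $T_0\otimes\mathbb Z_p$.

A nondegenerate sublattice $T'\subset T_0\otimes\mathbb Z_p$ of rank five contains a primitive isotropic vector $v$. Its divisibility $p^a$ in $T'$ has $a\ge0$. Hence
$$\operatorname{ord}_p\operatorname{disc}T'=2a+\operatorname{ord}_p\operatorname{disc}(v^\perp/v)\ge-3\operatorname{ord}_pI .$$

The lattice $T_0$ has rank $b_2-2\ge5$. Split $T_0\otimes\mathbb Z_p$ into orthogonal blocks of rank one or two, ordered by increasing valuation of their scales. Blocks of rank two are needed only for $p=2$. Take the first blocks, of total rank five or six. They contain a primitive isotropic vector, so the last of them and all later blocks are integral.

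If the total rank is five, the inequality above applies. If it is six, replace the last block by a vector of minimal norm valuation in it. This loses at most a factor $2$. Altogether
$$|\operatorname{disc}T_0|\ge\frac1{2I^3}.\tag{4.8}$$

*Step 5.* By (4.6)–(4.8) and the inequality of the means,
$$\sum_i|\omega_i|\ge\delta\,\big(2I^5\operatorname{disc}Q\big)^{-1/\delta}\ge I^{-5/\delta}\big(\delta-\log(2\operatorname{disc}Q)\big).$$
Insert this in (4.5) and use $5n<\delta$. ∎

**Theorem 4.6.** *There is $w\in W$ for which $u_w(D)$ is a curve.*

*Proof.* Otherwise both propositions apply. Put $\delta'=\delta-\log(2\operatorname{disc}Q)$. For $k=1$ we have $r\ge\max(6,n-1)$, and the bounds are incompatible:

| $n$ | 6 | 7 | 8 | 9 |
|---|---|---|---|---|
| $\delta'>$ | 33.2 | 37.2 | 42.6 | 48.3 |
| $P_n<$ (Prop. 4.5) | 103 | 235 | 410 | 671 |
| $P_n\ge$ (Prop. 4.4) | 103 | 257 | 643 | 1609 |

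For $k\ge2$ we have $\delta'>4n+14$. This gives $P_n<46,\ 101,\ 222,\ 491$ for $n=6,7,8,9$. Each of these is less than $20^{n/4}$. ∎

## 5. A linear system on a surface

We use the following form of Brylinski's theorem [Bry]. With coefficients in a field, the Radon transform is an equivalence between the categories of perverse sheaves on $B$ and on $B^\vee$, modulo constant sheaves. It preserves characteristic cycles away from the zero sections. We write $H_t\subset B^\vee$ for the hyperplane defined by $t$.

**Proposition 5.1.** *There are a nondegenerate surface $Y\subset B^\vee$ and a local system $\mathcal L$ of rank one and order at most two on an open subset of $Y$, such that $IC(V)$ is the nonconstant part of the Radon transform of $IC(Y,\mathcal L)$.*

*Proof.* Let $u_w(D)$ be a curve. A *marked line* is a general line together with a translate of $w$ under monodromy.

Translation by the section $w$ changes $\sigma$ by a two-form on the universal marked line. This form is pulled back from a two-form $\sigma_w$ on the space of marked lines [FWZ2, proof of Lem. 3.3]. It vanishes on the lines through a fixed point $t$, and its contraction with a motion of $t$ is the corresponding component of $du_w$.

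The tangent space at a line $\mathbb P(E)$ is $E^\vee\otimes\mathbb C^{n+1}/E$. The vanishing just stated means that $\sigma_w$ is the product of the area form on $E^\vee$ and a quadratic form on $\mathbb C^{n+1}/E$. The kernel of $du_w$ is the kernel of this quadratic form. So it defines a hyperplane $H\supset\ell$ in $B$ that does not depend on $t\in\ell$.

By Theorem 2.3(4), the fibre of $u_w$ in $D/\operatorname{Stab}(w)$ maps birationally onto the space of lines through $t$ in $H$. This holds for general $t\in H$. So $H$ is constant along a lift of the Grassmannian of lines in $H$. The lift is birational, as it is so over a general pencil.

These Grassmannians have codimension two. Hence the hyperplanes $H$ form a surface $Y$, and the space of marked lines is birational to a Grassmann bundle over a finite cover of $Y$. The preimage of $Y\cap H_t$ in that cover maps onto $u_w(D)$.

Therefore $V$ occurs in the Radon transform of $IC(Y,\mathcal L)$ for some irreducible complex local system $\mathcal L$ with finite monodromy. By Brylinski's theorem it is the whole nonconstant part. The surface $Y$ is nondegenerate because the period map is generically finite.

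Let $e$ be the rank of $\mathcal L$. The multiplicity of $IC(V)$ along a divisor is $\operatorname{rk}(\gamma_s-1)$. It is at most two, and it is one if $\gamma_s$ is unipotent. There are three cases.

*The dual of $Y$ is a hypersurface.* The monodromy around it is unipotent with multiplicity $e$. So $e=1$.

*$Y$ is the tangent surface of a curve.* Let $e_0$ be the rank of the invariants of $\mathcal L$ around the cuspidal edge. The multiplicity along the dual of the edge is at least $2e-e_0$. If $e\ge2$, then $e=e_0=2$ and the monodromy is unipotent with multiplicity two. So $e=1$.

*$Y$ is a cone.* Its degree $d$ is at least $n-1\ge5$. Pass to the ruled surface over $Y$, with contracted section $E$, and let $e_0$ be the rank of the invariants of $\mathcal L$ around $E$. A general hyperplane through the vertex pulls back to $E$ together with $d$ rulings.

The vanishing cycles of its equation form a perverse sheaf on $E$. It has generic rank $e-e_0$, and multiplicity $e$ at each of the $d$ nodes. Its Euler characteristic is thus at least $ed-2(e-e_0)$. The direct image to $Y$ has a skyscraper summand of dimension at most $e_0$ at the vertex. So the multiplicity of $IC(Y,\mathcal L)$ at the vertex is at least $e(d-2)\ge3$. This is impossible.

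Finally, $\mathcal L$ is self-dual because $V$ is. ∎

Let $S$ be the normalization of $Y$ if $\mathcal L$ is trivial, and the normal double cover defined by $\mathcal L$ otherwise. Let $\tilde S$ be its minimal resolution, $K$ its canonical class and $C\subset\tilde S$ a general hyperplane section. A superscript $\mathcal L$ denotes the whole space in the first case and the anti-invariant part in the second.

The decomposition theorem for the universal hyperplane section gives
$$H^1(C)^{\mathcal L}=V_t\oplus H^1(\tilde S)^{\mathcal L},\qquad IH^2(S)^{\mathcal L}_{\rm prim}=T.\tag{5.1}$$
So $H^0(K)^{\mathcal L}$ is spanned by one form $\sigma_S$. Adjunction and Kawamata–Viehweg vanishing give $h^0(K+C)^{\mathcal L}=n+1$. Thus
$$H^0(K+C)^{\mathcal L}=\sigma_S\cdot H^0(B^\vee,\mathcal O(1)).\tag{5.2}$$
If $K\cdot C=0$, then $\sigma_S$ has no zeros on $S$ in codimension one. In that case $S$ is an abelian surface or a K3 surface with rational double points.

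**Proposition 5.2.**

1. *If $\mathcal L$ is trivial, then $S$ is an abelian surface or a K3 surface with rational double points. It has Picard number one, and the complete system $|C|=B$ embeds it.*
2. *If $\mathcal L$ is nontrivial and $b_3(X)=0$, then $S$ is a K3 surface with rational double points.*

*Proof.* (1) Let $q_S$ be the irregularity of $\tilde S$. Then $\chi(\mathcal O)=2-q_S\ge0$, and $C$ has genus $n+q_S$. The system $\mathcal O_C(1)$ is special and birational. Clifford's theorem gives $K\cdot C=0$ or $K\cdot C\le2q_S-1$.

If $q_S=0$, then $\tilde S$ is a K3 surface. The remaining statements follow from (5.1), (5.2) and [SD].

If $q_S=1$, the Kodaira dimension is positive, and $K\cdot C\le1$. By the Hodge index theorem the minimal model has $K^2=0$. It is thus elliptic over an elliptic curve, and $K$ numerically contains a fibre. This fibre would have degree at most one, which is impossible.

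If $q_S=2$, the minimal model $S_0$ has $b_2=6$. Since $\dim T\ge5$, it has Picard number one, so it is abelian. Let $C_0$ be the image of $C$ and $m_i\ge1$ the multiplicities of the base points. Then $\sum m_i=K\cdot C\le3$. Put $e=\sum\binom{m_i}2\le3$, so that $C_0^2=2n+2+2e$.

If there is a base point, (5.2) shows that $C_0$ is not $e$-very ample. By [BS] there is then an effective divisor $E$ with $E^2<\frac12C_0\cdot E<e+1$. On an abelian surface of Picard number one this forces $e=3$ and $C_0^2=18$, contrary to $n\ge6$. So $S=S_0$, and the same criterion shows that $C$ is very ample.

(2) The decomposition theorem embeds $H^1(\tilde S)^{\mathcal L}$ in $IH^2(B,V)\subset H^3(X)$, so it vanishes. Let $C\to\bar C$ be the double cover and $\eta$ its defining line bundle. By (5.2), the moving part of $|K_{\bar C}+\eta|$ maps $\bar C$ birationally onto $Y\cap H_t$.

If $K\cdot C>0$, this system has a base point $p$, and $p-\eta$ is effective. Then $\bar C$ has a pencil of degree two and the moving part is contained in $|K_{\bar C}|$. This contradicts birationality, so $K\cdot C=0$. An antisymplectic involution of an abelian surface has an anti-invariant one-form, so $\tilde S$ is a K3 surface. ∎

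## 6. Beauville–Mukai systems

In this section $\mathcal L$ is trivial. Over the generic point of $|C|$, let $P^j$ be $\operatorname{Pic}^j(C)$ in the K3 case, and a fibre of the summation map $\operatorname{Pic}^j(C)\to S$ in the abelian case.

Then $P^j$ is birational to the moduli space $M_j$ of sheaves on $\tilde S$ with Mukai vector $v=(0,C,\chi)$, or to its Albanese fibre. We take $\chi\neq0$ and a generic polarization. The variety $M_j$ is locally factorial and terminal, with $H^2(M_j)=v^\perp$. If $v$ is primitive, it is smooth of $\mathrm{K3}^{[n]}$-type or generalized Kummer type. Otherwise it is singular. See [Yos], [KLS], [PR]; the O'Grady cases do not occur since $n\ge6$.

**6.1. Torsors.**

**Lemma 6.1.**

1. *After a deformation of $X$ that preserves projectivity, $\rho(X)=2$ and the integral variation $\Lambda$, the fibration has a section over a general line.*
2. *A $P^0$-torsor with a section over a general line is isomorphic to some $P^j$.*

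*Proof.* (1) Choose a component in each singular fibre over $\ell$. This gives a torsor under the identity component $\Omega_B|_\ell/j_*\Lambda$ of the Néron model. Its topological class lies in
$$H^2(\ell,j_*\Lambda)=\Lambda\big/\textstyle\sum_s(\gamma_s-1)\Lambda.$$
Changing the component at $s$ changes this class by an arbitrary element of $\Lambda_s$. By Lemma 2.2 we can make it zero.

The torsor then comes from a class $c\in H^1(\ell,\Omega_B|_\ell)=H^1(B,\Omega_B)=\mathbb C$. It is torsion since $X$ is projective, so $c$ lies in the image of the rational space $T$.

The Shafarevich–Tate twist of $X$ by $-c$ is a Kähler deformation of $X$ [AR], [SV]. Its period has the form $\sigma+q(\sigma,y)\lambda$ with $y\in T$, so it is projective with $\rho=2$. It has a section over $\ell$. The same holds over a general line, since a torsion class is locally constant in the line.

(2) Let $N\subset W$ be the Mordell–Weil group of $P^0$ over $\ell$, modulo its torsion subgroup $\Gamma$. The base points $e_i$ of the pencil $\ell$ are permuted by the full symmetric group, and their differences span a root system of type $A$ in $N$. The elements of $N$ are represented by divisors on the blow-up of $\tilde S$ at the base points. So they pair integrally with the roots, and the roots are primitive in $N$.

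The sections of the torsor over $\ell$, modulo $\Gamma$, form an affine space under $N$. The monodromy preserves the degree with respect to an ample class, which is a positive definite quadratic function. So it fixes a point of the rational affine space, and this point is unique since $W^G=0$. We thus obtain an invariant coset $y+N\subset W$, which is additive in the torsor.

Invariance under the reflections shows that $y$ is a weight. So the coset is that of $je_1$ for some $j$, which is the coset of $P^j$.

After subtracting $P^j$, the torsor has an invariant $\Gamma$-orbit of sections over the general line. The sections in $\Gamma$ extend over $U$. Evaluating the orbit at $t$ gives a rational map from $\Sigma$ to a torsor under an abelian variety, so it is constant. We obtain a finite cover of an open subset of $B$ inside the torsor. It splits over a general line, hence it splits. So the torsor is trivial. ∎

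We assume from now on that $X$ is as in Lemma 6.1(1).

**6.2. The lattice.**

**Proposition 6.2.** *The generic fibre of $f$ is a $P^0$-torsor.*

*Proof.* Put $J=H_1(C,\mathbb Z)$, with its intersection form. Scale the embedding $\Lambda\subset J_{\mathbb Q}$ so that the vanishing cycles $v'$ of nodal tangent sections are primitive in $\Lambda$.

If $S$ is smooth, then $\Delta$ is its dual variety. By Lemma 2.2 and Lefschetz theory, $\Lambda=\ker(J\to H_1(S,\mathbb Z))$, as required. It remains to show that a singular K3 surface cannot occur.

*Step 1: comparison of $\Lambda$ and $J$.* Each singular point $p$ gives a hyperplane in $\Delta$. A point of type $D$ or $E$ would give the monodromy of a starred Kodaira fibre. That monodromy either has the eigenvalue $-1$, or acts on the limit Hodge bundle by the inverse of the eigenvalue of types II, III, IV. This is excluded by 2.2.

So $p$ has type $A_{k_p-1}$. The monodromy is the $k_p$-th power of the transvection in the vanishing cycle $v_p$ of a general section through $p$. That section is irreducible, so $v_p$ is primitive in $J$.

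Let $l$ be a prime. The class $v_p$ is not invariant modulo $l$. Otherwise it would define a connected étale cover of $S^{\rm reg}$ that splits over a general section through $p$, contrary to Bertini's theorem.

Apply Brylinski's theorem over $\mathbb F_l$. The perverse sheaf $\mathbb F_{l,S}[2]$ has only one constituent that is not a skyscraper. So $J/l$ has at most one nontrivial constituent, and that one is ramified along the dual of $S$. The subspace $F\subset J/l$ orthogonal to all the $v'$ therefore has only trivial constituents.

If the monodromy acted nontrivially on $F$, then some $v_p$ would be invariant modulo $l$. So it acts trivially, and no $v_p$ lies in $F$. Hence, for each $p$, the intersection numbers $v_p\cdot v'$ generate $\mathbb Z$.

Applying the transvections now gives
$$k_p\mathbb Zv_p\subset\Lambda\cap\mathbb Qv_p=j_p\mathbb Zv_p\subset\mathbb Zv_p$$
for some $j_p\mid k_p$. By Lemma 2.2, $\Lambda\subset J$. The group $\Gamma=J/\Lambda$ has trivial monodromy, so it is a quotient of $H_1(S^{\rm reg},\mathbb Z)$. It is generated by the $v_p$.

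*Step 2: counting divisors.* The group $\Gamma$ acts on $X$ by symplectic translations. The action is regular, because it is trivial on the Picard group of rank two. By Lemma 6.1(2), $X/\Gamma$ is birational to some $M_j$.

Let $\hat X\to X/\Gamma$ be a $\mathbb Q$-factorial terminalization. Its Picard number is $\rho(M_j)=2+\sum(k_p-1)$. So it has $\sum(k_p-1)$ exceptional divisors.

These divisors lie over fixed loci of codimension two. Such a locus is symplectic, so it dominates a divisor of $B$, and it is a double locus of the fibres there. Its pointwise stabilizer consists of the elements of $\Gamma$ in the torus of the Néron model.

Over the dual of $S$ this stabilizer is trivial. Over the hyperplane of $p$ there are at most $k_p/j_p$ double loci, with stabilizer $\langle v_p\rangle\cong\mathbb Z/j_p$. They contribute at most $(k_p/j_p)(j_p-1)$ divisors. Comparing the two counts gives $j_p=k_p$ for all $p$.

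*Step 3: the fixed loci meet.* Fix a prime $l$ dividing some $k_p$. For each $p$ with $l\mid k_p$, choose $g_p\in\langle v_p\rangle$ of order $l$. It fixes the double locus $F_p$ pointwise. Choose an exceptional divisor $E_p$ over $F_p$.

The $E_p$ have negative Beauville–Bogomolov square. They are orthogonal to each other and to the pullback $y$ of an ample class on $X/\Gamma$. For any $e\le n$ of them, the Fujiki relation on $\hat X$ gives
$$y^{2n-2e}\prod E_p^2\ne0.$$
So the corresponding $F_p$ have a common point. At that point the $g_p$ are commuting symplectic maps with distinct fixed spaces of codimension two. Their normal planes are mutually orthogonal, so these $g_p$ are linearly independent over $\mathbb F_l$.

The group $\Gamma$ acts symplectically on the quasi-étale cover of $S$ that it defines, which is birational to a K3 surface or an abelian surface. In the first case $\Gamma$ has at most four generators [Nik]. In the second it is an extension of a cyclic group by translations, so it has at most five. Since $n\ge6$, all the $g_p$ are independent.

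Hence the $l$-part of $\Gamma$ is the direct sum of the $l$-parts of the groups $\langle v_p\rangle$. So $H_1(S^{\rm reg},\mathbb Z)$ has a character that is ramified at a single point $p$ and whose order is the exact power of $l$ dividing $k_p$.

This character corresponds to a class of $H^2(\tilde S,\mathbb Z)$ in the dual of the lattice $A_{k_p-1}$, of the same order in the discriminant group. The square of such a class is not an integer, a contradiction. ∎

## 7. Deformation types in dimension at least twelve

*Proof of Theorem 1.1.* By Lemma 2.1 we may assume that $X$ has a general minimal fibration. Theorem 4.6 provides a curve, and Proposition 5.1 provides the pair $(Y,\mathcal L)$.

If $\mathcal L$ is nontrivial, then (5.1) and Proposition 5.2(2) give case (3). The involution is antisymplectic because $\sigma_S$ is anti-invariant.

Let $\mathcal L$ be trivial. By Lemma 6.1 and Proposition 6.2, a deformation of $X$ is birational to some $M_j$. A $\mathbb Q$-factorial terminal symplectic variety that is birational to a smooth one is itself smooth [Nam], [GLR]. So the Mukai vector is primitive. Birational irreducible holomorphic symplectic manifolds are deformation equivalent [Huy]. Thus we are in case (1) if $S$ is a K3 surface, and in case (2) if $S$ is abelian. ∎

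In cases (1) and (2), the polarization types of all Lagrangian fibrations on $X$ are given by [W1] and [W2]. So in dimension at least twelve, with $b_2\ge7$, any further polarization type would have to occur on a manifold as in case (3).
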